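# Irreducible restrictions of cross-characteristic representations of finite classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a finite symplectic, unitary or orthogonal group of dimension $n$, defined over $\mathbb F_q$. We prove that a cross-characteristic module of dimension greater than $q^{Cn}$, with $C$ an absolute constant, is reducible over every proper subgroup, apart from subgroups fixing a subspace of dimension at most two or a quadratic form. Symplectic groups over fields of odd order have no exceptions. For large $n$ we also confine the irreducible subgroups on an arbitrary module to six geometric families. As an application, we prove a maximality theorem for cross-characteristic classical subgroups in the Aschbacher–Scott program. The results hold for every $q$ and every non-defining characteristic.

## 1. Introduction

Fix an algebraically closed field $\mathbb F$ of characteristic $p\ge 0$. By Aschbacher's theorem [A], the maximal subgroups of a finite classical group are either geometric or belong to a class $\mathcal S$ of normalizers of irreducible quasisimple groups. Deciding which members of $\mathcal S$ are maximal leads to the following question.

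**Irreducible Restriction Problem.** *Given an almost quasisimple group $H$, for which subgroups $G<H$ and which $\mathbb FH$-modules $V$ with $\dim V>1$ is $V{\downarrow}_G$ irreducible?*

For symmetric and alternating groups, Kleshchev, Morotti and Tiep proved the missing reduction theorems in [KMT1] and a companion paper, and obtained the classification in [KMT2]. Double covers are treated in [KMT3].

For groups of Lie type in non-defining characteristic, Kleshchev and Tiep [KT] solved the problem when $SL_n(q)\le H\le GL_n(q)$. Several families of small rank are also done, see [Ng, NT, SF]. Seitz [Se] determined the possible pairs of groups when $G$ and $H$ are of Lie type in the same characteristic and the fields have more than three elements. We know of no earlier reduction theorem for arbitrary subgroups of symplectic, unitary and orthogonal groups of unbounded rank. The purpose of this paper is to prove one.

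Let $q$ be a power of a prime $\ell\ne p$. Let $S$ be a quasisimple classical group whose natural module $N$ has dimension $n$ over $K$. Here $K=\mathbb F_{q^2}$ if $S$ is unitary, and $K=\mathbb F_q$ otherwise. In Theorems A and B we assume:

$(*)$ *$S$ is symplectic, unitary or orthogonal, and $H$ is almost quasisimple with $H^{(\infty)}=S$. The group $S$ acts non-trivially on the $\mathbb FH$-module $V$. The subgroup $G<H$ does not contain $S$, and $V{\downarrow}_G$ is irreducible.*

**Theorem A.** *There is an absolute constant $n_0$ such that, if $(*)$ holds and $n\ge n_0$, then $G$ preserves (up to scalars) one of the following structures on $N$:*

1. *a proper non-zero subspace;*
2. *a decomposition into two subspaces of dimension $n/2$;*
3. *a vector space structure over a proper extension field of $K$;*
4. *a tensor decomposition with a factor of dimension $2$;*
5. *a realization of $N$ over a subfield of index $2$ in $K$;*
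6. *a quadratic form, with $S$ symplectic and $q$ even.*

The main result says that almost nothing on this list survives unless $V$ is very small.

**Theorem B.** *There is an absolute constant $C$ such that, if $(*)$ holds and $\dim V>q^{Cn}$, then one of the following holds:*

1. *$S$ is orthogonal, and $G$ stabilizes a $1$-space or a non-degenerate $2$-space;*
2. *$S$ is unitary, and $G$ stabilizes a non-degenerate $1$-space;*
3. *$S$ is symplectic, $q$ is even, and $G$ normalizes a subgroup $\Omega_n^{\pm}(q)$.*

*In particular, for $q$ odd, an $\mathbb F Sp_n(q)$-module of dimension greater than $q^{Cn}$ is reducible over every proper subgroup.*

Next we regard the classical group as the subgroup and ask for its overgroups. Linear groups are now included. Tensor indecomposability refers to projective representations.

**Theorem C.** *There is an absolute constant $C'$ with the following property. Let $S<SL(V)$ be a quasisimple classical group in characteristic $\ell\neq p$ which is irreducible, primitive and tensor indecomposable on $V$, with $\dim V>q^{C'n}$. Let $X$ be a finite quasisimple group with $S<X\le SL(V)$. Then one of the following holds:*

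1. *$X$ is a classical group in characteristic $p$, and $V$ is its natural module up to duality and a field automorphism;*
2. *there is a quasisimple group $S^+$ with $S<S^+\le X$, defined over the same field as $S$, such that $(S,S^+)$ has type*
$$(SU_n,SU_{n+1}),\quad(\Omega_n,\Omega_{n+1}),\quad(\Omega_n,\Omega_{n+2}),$$
*or, for $q$ even, $(Sp_n,\Omega_{n+2})$ or $(\Omega_n,Sp_n)$.*

**Corollary D.** *Let $S$ and $V$ be as in Theorem C, with $p>0$. Let $\Gamma$ be a finite quasisimple classical group on $V$ in which $N_\Gamma(S)$ belongs to $\mathcal S$. Suppose that $\dim V$ is not a power of $\ell$, and that $V$ does not extend to a group $S^+$ as in Theorem C(2). Then $N_\Gamma(S)$ is a maximal subgroup of $\Gamma$.*

We make some comments on these statements.

The largest irreducible representations of $S$ have dimension $q^{n^2/4+O(n)}$, or $q^{n^2/2+O(n)}$ in the unitary case. So Theorem B leaves only the very bottom of the range. Its threshold is best possible up to the value of $C$: for $q$ odd, the Weil modules of $Sp_n(q)$, of dimension $(q^{n/2}\pm1)/2$, stay irreducible over $Sp_{n/b}(q^b)$.

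The exceptions in Theorem B play the role of the subgroup $\mathsf S_{n-1}$ in [KMT1], and they cannot all be removed. For example, let $p=0$ and let $q\ge4$ be even. Induce to $\Omega^+_{2m}(q)$ a non-trivial linear character of the stabilizer of a maximal totally singular subspace. The resulting module has dimension $\prod_{i=1}^{m-1}(q^i+1)$, and by Mackey's formula it is irreducible over $Sp_{2m-2}(q)$.

We do not classify the modules occurring in the three exceptional cases, nor those below the threshold. The constants are effective, but we have not computed them. Imprimitive and tensor decomposable modules, excluded in Theorem C, are studied in [HHM] and [MT]. Our results depend on the classification of finite simple groups.

Three earlier ideas enter the proofs. One is to measure a module by the ranks of its weights on an abelian unipotent subgroup, following Howe and Gurevich–Howe [GH]. Another is to contradict irreducibility by exhibiting a small submodule for a subgroup of small index, as in [MT, MMT, MRT]. The third is to construct non-scalar endomorphisms as orbit sums, as in [KMT1, §6].

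Section 2 introduces weights and rank. In Section 3 we show that an irreducible subgroup has no short orbits on $N$. Section 4 deals with the large geometric subgroups. Its main point is Proposition 4.3, where a parabolic subgroup of large but bounded depth makes the estimates work for small $q$. Section 5 concerns overgroups in characteristic $p$. The main results are proved in Section 6.

## 2. Preliminaries

### 2.1. Groups and modules

All implied constants are absolute, and *large* means greater than a suitable absolute constant. We always assume that $n$ is large. Until Section 5, $S$ is not linear, $m$ is the Witt index of $N$, and $V$ is an irreducible $\mathbb FH$-module on which $S$ acts non-trivially. Thus $V{\downarrow}_S$ is a sum of non-trivial irreducible modules.

The group $S$ is a quotient of $Sp(N)$, $SU(N)$ or $\mathrm{Spin}(N)$ by a central $\ell'$-subgroup. We let this covering group act on both $N$ and $V$, and denote it by $S$ as well. Automorphisms of $S$ are induced by semisimilarities of $N$, and $|\mathrm{Out}(S)|\le q^{O(1)}$; see [KL].

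For a subgroup $G\le H$ we may assume $Z(H)\le G$. We write $G_0$ for the preimage of $G\cap S$ in the covering group.

**Lemma 2.1.** *Suppose that $V{\downarrow}_G$ is irreducible. If $J\le G_0$ and $U\ne0$ is a $J$-submodule of $V$, then*
$$\dim V\le q^{O(1)}\,[G_0:J]\dim U.$$

*Proof.* The $G$-translates of $U$ span $V$, and $Z(H)$ acts by scalars. ∎

We use two consequences of the Landazuri–Seitz bounds [LS]. A non-trivial irreducible cross-characteristic module of a classical group has dimension at least $q^{-O(1)}|N|^{1/2}$. If a quasisimple group $T$ of Lie type has such a module of dimension $d$, then $\log|T|=O(\log^2d)$.

### 2.2. Unipotent subgroups and weights

In the unitary case we take the form on $N$ to be skew-hermitian. Forms are linear in the first variable. Fix a non-trivial character $\psi_0:\mathbb F_q\to\mathbb F^\times$, and put $\psi=\psi_0\circ\mathrm{Tr}_{K/\mathbb F_q}$. Unipotent groups of isometries are identified with their lifts to $S$.

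Let $Y\subseteq N$ be totally singular. Write
$$N=Y\oplus N'\oplus Y^\sharp,$$
where $Y^\sharp$ is totally singular and dual to $Y$, and $N'=(Y\oplus Y^\sharp)^\perp\cong Y^\perp/Y$. We use the following subgroups:

- $Q_Y$ is the unipotent radical of the stabilizer of $Y$, consisting of the elements trivial on $Y$ and on $Y^\perp/Y$.
- $C_Y\le Z(Q_Y)$ consists of the elements of $Q_Y$ trivial on $Y^\perp$.
- $S_Y$ is the pointwise stabilizer of $Y\oplus Y^\sharp$ in $S$.

For $y\in Y$ and $v\in Y^\perp$, the group $Q_Y$ contains an Eichler transformation
$$u(y,v):x\longmapsto x+(x,y)v\pm(x,v)y+c\,(x,y)y.$$
The sign is minus in the orthogonal case, and $c$ is a suitable scalar, taken to be $0$ if $v\in Y$. This element fixes all vectors orthogonal to $y$ and $v$. These elements generate $Q_Y$ modulo $C_Y$.

A character $\gamma$ of $C_Y$ determines a sesquilinear form $\dot\gamma$ on $Y$ by
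$$\gamma(u(y,v))=\psi(\dot\gamma(v,y)).$$
In the symplectic and unitary cases, we also write $\psi_0(s\gamma(y))$ for its value on the transvection $x\mapsto x+s(x,y)y$.

This identifies the characters of $C_Y$ with the quadratic, hermitian or alternating forms on $Y$, for $S$ symplectic, unitary or orthogonal respectively. Restriction of characters corresponds to restriction of forms. We call $\gamma$ a *weight on $Y$* if its eigenspace $V_\gamma$ is non-zero. A direct calculation shows that
$$[u(y,v),u(y',v')]\ \text{ acts on }V_\gamma\text{ as }\ \psi\big(\pm(v,v')\,\dot\gamma(y',y)\big).\tag{2.2}$$

The characters of $Q_Y/C_Y$ correspond to the linear maps $\chi:Y\to Y^\perp/Y$, via $u(y,v)\mapsto\psi((v,\chi y))$. Those occurring in $V$ are the *linear weights on $Y$*.

**Lemma 2.3.** *Let $Y_0\subseteq Y$ be totally singular.*

1. *For every linear weight $\chi$ on $Y_0$ there is a weight $\gamma$ on $Y$, vanishing on $Y_0$, such that $\dot\gamma(v,y)=(v,\chi y)$ for $v\in Y$ and $y\in Y_0$. Every weight on $Y$ vanishing on $Y_0$ is related in this way to some linear weight on $Y_0$.*
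2. *For every linear weight $\chi$ on $Y$ there is a linear weight on $Y_0$ which takes values in $Y^\perp/Y_0$ and reduces to $\chi|_{Y_0}$ modulo $Y$.*

*Proof.* All the groups involved have order prime to $p$. For (1), decompose $V^{C_{Y_0}}$ under $C_Y$ and under $Q_{Y_0}$, and compare the restrictions to $C_Y\cap Q_{Y_0}$. For (2), compare restrictions to $Q_Y\cap Q_{Y_0}$. ∎

### 2.3. Rank

The *rank* of $\gamma$ is the rank of $\dot\gamma$. The *rank* $r(V)$ is the largest rank of a weight on any totally singular subspace. We call $\gamma$ *hyperbolic* if $\dot\gamma$ is non-degenerate and $\gamma$ vanishes on two complementary subspaces.

A form of rank $s$ vanishes on a subspace of codimension at most $s/2+1$. It also has hyperbolic subspaces of all even dimensions up to $s-2$. By Witt's theorem, if $\dim Y\le r(V)-2$ is even, then all hyperbolic forms on $Y$ are weights, and they have equal multiplicities.

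**Lemma 2.4.** *With $r=r(V)$, we have $\dim V\le q^{O(1)}|N|^{2r+3}$.*

*Proof.* We may assume that $V$ is irreducible over $S$. If $m\le r+2$, then $n\le2r+6$, and we use $\dim V\le|S|^{1/2}$.

Otherwise choose $Y$ of dimension $r$ carrying a weight $\gamma$ of rank $r$. Let $y,y'$ span a totally singular plane $E\subseteq N'$. Consider a weight $\beta$ on $Y\oplus E$ extending $\gamma$. The form $\dot\beta$ has rank $r$ and is non-degenerate on $Y$, so it is determined by its values on $(Y\oplus E)\times Y$.

Therefore $\beta(u(y,y'))$ is determined by the restriction of $\beta$ to $C_{Y\oplus E}\cap Q_Y$. Hence $u(y,y')$ acts on $V_\gamma$ as an element of $\mathbb FQ_Y$. The same then holds for its $S_Y$-conjugates, which generate the quasisimple group $S_Y$.

So an irreducible $Q_Y$-submodule of $V_\gamma$ is stable under $Q_YS_Y$. Its dimension is at most $|Q_Y|$, which gives $\dim V\le[S:S_Y]\le|N|^{2r}$. ∎

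## 3. Orbits of irreducible subgroups

### 3.1. Totally singular subspaces

For $1\le i\le6$, say that $V$ has property $(P_i)$ if some linear weight on an $i$-space is injective and has totally singular image.

**Lemma 3.1.**

1. *If $r(V)\ge4i+6$, then $V$ has $(P_i)$.*
2. *Suppose that $V$ has $(P_i)$ and $V{\downarrow}_G$ is irreducible. Then the pointwise stabilizer in $G_0$ of any totally singular $2i$-space has index at least $q^{-O(1)}|N|^i$.*

*Proof.* (1) Take a hyperbolic weight on a space of dimension $4i+4$, and a $(2i+2)$-subspace on which it vanishes. By Lemma 2.3(1), this subspace carries an injective linear weight. The image of that weight contains a totally singular $i$-space. Apply Lemma 2.3(2) to its preimage.

(2) Let $\chi:Y\to Y^\perp/Y$ be as in $(P_i)$, with image $E/Y$. The weight $\chi$ has at least $q^{-O(1)}|N|^i$ conjugates under $S_Y$. So its eigenspace has dimension at most $q^{O(1)}|N|^{-i}\dim V$. This eigenspace is stable under the pointwise stabilizer of $E$ in $S$. All totally singular $2i$-spaces are conjugate under $S$, so Lemma 2.1 applies. ∎

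### 3.2. Short orbits

The next result needs no assumption on the rank.

**Proposition 3.2.** *Suppose that some totally singular plane is spanned by two vectors whose $G_0$-orbits have length at most $|N|^{2/5}$. Then $V{\downarrow}_G$ is reducible.*

*Proof.* Assume that $V{\downarrow}_G$ is irreducible. By Lemma 3.1(2), $V$ does not have $(P_1)$.

For a singular point $x$, put $A_x=Q_x$ if $S$ is orthogonal, and $A_x=C_x$ otherwise. Let $e_x\in\mathrm{End}_{\mathbb F}(V)$ be the averaging projector onto $V^{A_x}$.

We first check that $e_x\ne0$. Since $m$ is large, the zero form is a weight on every totally singular $3$-space. This settles the symplectic and unitary cases. In the orthogonal case, take a linear weight $\chi$ on such a $3$-space, and choose $y\ne0$ with $\chi y$ singular or zero. Lemma 2.3(2) gives a linear weight on $\langle y\rangle$ with totally singular image. This weight is zero, because $(P_1)$ fails.

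Let $f$ be one of the two given vectors, and let $\mathcal O$ be the $G$-orbit of $\langle f\rangle$. By Schur's lemma,
$$\sum_{x\in\mathcal O}e_x\ \text{ is a scalar.}\tag{3.3}$$

Choose a totally singular $(m-4)$-space $R\subseteq f^\perp$ with $f\notin R$. Then $|R^\perp|\le q^{O(1)}|N|^{1/2}$. The stabilizer of $\langle f\rangle$ in $S$ has two orbits on the other singular points, each of length at least $q^{-O(1)}|N|$.

Move $R$ by a random element of this stabilizer. The expected number of points of $\mathcal O\setminus\{\langle f\rangle\}$ in $R^\perp$ is at most $q^{O(1)}|N|^{2/5-1/2}<1$. So we may assume that there are none.

Enlarge $R$ by one dimension to a totally singular space $Y\subseteq f^\perp$ with $f\notin Y$, and choose $N'$ to contain $f$. Let $\theta:Y\to N'$ have kernel $R$ and image $\langle f\rangle$. We consider $\theta$-components for the conjugation action of $Q_Y$ on $\mathrm{End}_{\mathbb F}(V)$.

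Let $x\in\mathcal O$ with $x\neq\langle f\rangle$. The hyperplane $Y\cap x^\perp$ of $Y$ is different from $R$, and $Y^\perp\cap x^\perp$ maps onto $Y^\perp/Y$. Hence $\theta$ is non-trivial on some element $u(y,v)$ fixing $x$. This element commutes with $e_x$, so the $\theta$-component of $e_x$ is zero. By (3.3), the $\theta$-component of $e_{\langle f\rangle}$ is zero too.

Now $e_{\langle f\rangle}$ commutes with $C_Y$ and with every $u(y,v)$ for which $v\perp f$. So its components are indexed by maps $Y\to\langle f\rangle$. The non-zero maps of this kind are conjugate under $SL(Y)$, which fixes $f$. Thus all non-trivial components vanish, and $e_{\langle f\rangle}$ commutes with $Q_Y$.

The stabilizer of $\langle f\rangle$ is maximal in $S$ and does not contain $Q_Y$. Hence the image of $e_{\langle f\rangle}$ is a non-zero $S$-submodule. The group $A_{\langle f\rangle}$ acts trivially on it, and therefore so does $S$. This is a contradiction. ∎

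### 3.3. Small modules in characteristic $\ell$

**Lemma 3.4.** *Let $T$ be a quasisimple group of Lie type over a field of order $q_T=\ell^f$, of untwisted rank $h$. Let $M$ be a non-trivial irreducible $T$-module over a finite field of characteristic $\ell$, with $|M|\le|T|^3$. Let $L$ be an absolutely irreducible constituent of $M$, and suppose that $h$ or $\dim L$ is large. Then $h$ is large, and:*

1. *some subgroup of index at most $q_T^{O(h)}$ fixes a $6$-dimensional subspace of $M$ pointwise;*
2. *either $L$ is a twist of the natural module or its dual, or $|M|\ge q_T^{h^2/6}$.*

*Proof.* Suppose that $L$ has $t$ non-trivial factors in Steinberg's tensor product theorem, and has field of definition $\mathbb F_{\ell^a}$. The set of positions of these factors is stable under translation by $a$ modulo $f$, so $t\ge f/a$. Since $\ell^{a\dim L}\le|M|\le|T|^3$, we obtain
$$\max(2,h)^t\le\dim L=O(h^2t).$$
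Thus $h$ is large, $T$ is classical, $t\le2$, and $\dim L=O(h^2)$.

By [Lü, Theorem 5.1], each non-trivial restricted factor has highest weight $\omega_1$, $\omega_2$ or $2\omega_1$, or, in type $A$, the dual of one of these or $\omega_1+\omega_h$. Apart from the natural module and its dual, these modules have dimension at least $h^2/3$. This proves (2).

For (1), take the parabolic subgroup obtained by deleting node $6$, and in type $A$ also node $h-5$. Let $Q$ be its unipotent radical. By [Sm], $L^Q$ contains the Levi module with the same highest weight as $L$. The large simple factor of the Levi subgroup acts trivially on this module, and a factor of type $A_5$ acts non-trivially. So the product of $Q$ with the large factor is as required. ∎

## 4. Large geometric subgroups

In this section $r(V)$ is large. To prove reducibility we may take $G$ to be the full stabilizer in $H$ of the structure in question.

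### 4.1. Parabolic subgroups

We need one geometric fact. *If $B$ is a $t$-dimensional subspace of a non-degenerate space of Witt index greater than $t$, then some totally singular $t$-space pairs perfectly with $B$.*

To see this, choose a totally singular $t$-space $E$ for which the pairing has maximal rank. If the pairing is not perfect, pick non-zero vectors $y\in E\cap B^\perp$ and $b\in B\cap E^\perp$. Let $E'$ be a hyperplane of $E$ containing neither of them. There is a singular vector $y'\in E'^\perp$ with $(y',b)\ne0$. Then $E'+\langle y'\rangle$ gives a pairing of larger rank, a contradiction.

**Proposition 4.1.** *Let $G$ stabilize a totally singular subspace $Y\neq0$, with $\dim Y\ge2$ if $S$ is orthogonal. Then $V{\downarrow}_G$ is reducible.*

*Proof.* Suppose not. The non-trivial group $C_Y$ is normal in $G$. By Clifford's theorem, all weights on $Y$ are non-zero and have the same rank $s$. The same holds for every $S$-conjugate of $Y$.

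The zero form is a weight on every totally singular subspace of dimension at most $m/2-1$. So $\dim Y>m/2-1\ge r(V)/2-1$. Restricting a weight of rank $r(V)$ now shows that $s$ is large.

Put $h=\lfloor s/2\rfloor+3$. Choose $Y_0$ of codimension $h$ in $Y$ on which some weight vanishes, and let $\chi$ be a linear weight on $Y_0$. Every totally singular subspace of $Y_0^\perp/Y_0$ of dimension less than $h$ lies in $Y'/Y_0$ for some $S$-conjugate $Y'$ of $Y$.

Suppose that $\chi$ has rank at least $h-1$. By the fact above, we can choose $Y'$ so that the pairing between $Y'/Y_0$ and $\chi(Y_0)$ has rank at least $h-1$. Lemma 2.3(1) then gives a weight on $Y'$ of rank at least $2(h-1)>s$, which is impossible.

So $\chi$ has rank at most $h-2$. Hence there is $Y_1\subseteq Y_0$, of codimension at most $h/2$, such that $\chi(Y_1)$ is totally singular. Choose $Y'$ with $\chi(Y_1)\subseteq Y'/Y_0$. Lemma 2.3(1) gives a weight $\gamma$ on $Y'$ such that $Y_1$ lies in the radical of $\dot\gamma$. Its rank is at most $3h/2<s$, a contradiction. ∎

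### 4.2. Orthogonal decompositions

**Proposition 4.2.** *Let $N=N_1\perp N_2$ with $2\le\dim N_1\le\dim N_2$, and with $\dim N_1\ge3$ if $S$ is orthogonal. If $G$ stabilizes $\{N_1,N_2\}$, then $V{\downarrow}_G$ is reducible.*

*Proof.* Suppose not. Let $T$ be the pointwise stabilizer of $N_2$ in $S$, and let $G^+$ be the stabilizer of $N_1$ in $G$. By Clifford's theorem, the composition factors of $V{\downarrow}_T$ form at most $[G:G^+]\le2$ orbits under $G^+$.

Choose a hyperbolic weight $\gamma$ on a totally singular $4$-space $Y_1\oplus Y_2\subseteq N_2$, vanishing on the planes $Y_1$ and $Y_2$. Let $A_i$ be generated by $C_{Y_i}$ and the elements $u(y,v)$ with $y\in Y_i$ and $v\in N_1$.

The groups $A_i$ are normalized by $T$, and they act on $V_\gamma$ through $A_i/C_{Y_i}\cong N_1\oplus N_1$. By (2.2), $A_1/C_{Y_1}$ permutes the $A_2$-eigenspaces of $V_\gamma$ regularly. Writing $\Pi$ for the permutation module of $T$ on $N_1$, we get
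$$V_\gamma{\downarrow}_T\cong V_\gamma^{A_2}\otimes\Pi\otimes\Pi.$$

Let $D$ be a composition factor of $V_\gamma^{A_2}$. Let $\mathcal D_a$ be the set of $G^+$-conjugates of composition factors of $D\otimes\Pi^{\otimes a}$. Since $\Pi$ is $G^+$-stable and has a trivial summand, these sets increase with $a$, and each determines the next. The set $\mathcal D_2$ consists of at most two orbits. Hence the sequence is constant from $a=1$ on.

Let $Z$ be the kernel of the action of $T$ on $N_1$; it is a central $\ell'$-subgroup. A tensor power of $\Pi$ contains the regular module of $T/Z$. Therefore $V{\downarrow}_T$ involves every irreducible $T$-module on which $Z$ acts as it does on $D$.

The Brauer characters of these modules restrict to a spanning set for the class functions on the $\ell$-elements of $T$. On the other hand, the sum of a Brauer character over the $\ell$-elements of a given Jordan type on $N_1$ depends only on the $G^+$-orbit of that character. So the $\ell$-elements of $T$ have at most $[G:G^+]$ Jordan types.

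By the assumption on $\dim N_1$, there are at least two such types. If $G\ne G^+$, then $\dim N_1=n/2$ and there are more than two. Either way we have a contradiction. ∎

### 4.3. Quadratic structures

We now consider three kinds of structure on $N$:

- a pair of complementary totally singular subspaces;
- a vector space structure over a quadratic extension of $K$;
- a realization over a subfield of index two in $K$.

By [KL, §§4.2, 4.3, 4.5], the $\ell$-elements of $G_0$ generate a classical group $R$ of index $q^{O(1)}$. Its type is given in the second column of the following table. The other columns are explained in the proof.

| $S$ | $R$ | $D$ | forms trivial on $C_R$ | $\kappa$ |
|---|---|---|---|---|
| $Sp_n(q)$ | $SL_{n/2}(q)$ | $SL_{j/2}(q)^2$ | pairs of quadratic forms | $q^{j}$ |
| $Sp_n(q)$ | $SU_{n/2}(q)$ | $SL_{j/2}(q^2)$ | quadratic over $\mathbb F_{q^2}$ | $q^{j}$ |
| $Sp_n(q)$ | $Sp_{n/2}(q^2)$ | $SL_{j/2}(q^2)$ | hermitian over $\mathbb F_{q^2}$ | $q^{j/2}$ |
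| $Sp_n(q)$ | $Sp_n(q^{1/2})$ | $SL_j(q^{1/2})$ | quadratic over $\mathbb F_{q^{1/2}}$ | $q^{j/2}$ |
| $SU_n(q)$ | $SL_{n/2}(q^2)$ | $SL_{j/2}(q^2)^2$ | pairs of hermitian forms | $q^{j}$ |
| $SU_n(q)$ | $\Omega_n(q)$ | $SL_j(q)$ | symmetric over $\mathbb F_q$ | $q^{j}$ |
| $SU_n(q)$ | $Sp_n(q)$ | $SL_j(q)$ | alternating over $\mathbb F_q$ | $1$ |
| $\Omega_n(q)$ | $SL_{n/2}(q)$ | $SL_{j/2}(q)^2$ | pairs of alternating forms | $1$ |
| $\Omega_n(q)$ | $SU_{n/2}(q)$ | $SL_{j/2}(q^2)$ | alternating over $\mathbb F_{q^2}$ | $1$ |
| $\Omega_n(q)$ | $\Omega_{n/2}(q^2)$ | $SL_{j/2}(q^2)$ | skew-hermitian over $\mathbb F_{q^2}$ | $q^{j/2}$ |
| $\Omega_n(q)$ | $\Omega_n(q^{1/2})$ | $SL_j(q^{1/2})$ | alternating over $\mathbb F_{q^{1/2}}$ | $1$ |

**Proposition 4.3.** *In each of these cases $V{\downarrow}_G$ is reducible.*

*Proof.* Suppose not. Fix a large multiple $j$ of $8$, and assume that $r(V)$ is large compared with $j$. The implied constants below do not depend on $j$.

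Choose a totally singular $j$-space $Y$, and also $Y^\sharp$, compatibly with the structure. In the three cases respectively, this means that $Y$ meets each of the two subspaces in dimension $j/2$, is a totally singular subspace over the extension field, or is defined over the subfield.

The stabilizer of $Y$ in $R$ is a parabolic subgroup with unipotent radical $Q_R=R\cap Q_Y$. Its index in $R$ is $O(|Q_R|)$. The derived group of its Levi subgroup is a commuting product $DR'$, where $D\le GL(Y)$ is as in the table and $R'\le S_Y$. Thus
$$[G_0:Q_RDR']\le q^{O(1)}|Q_R|.\tag{4.4}$$

Put $C_R=R\cap C_Y$. The fourth column lists the forms on $Y$ which are trivial on $C_R$. Pairs are combined by orthogonal sum. Forms over the extension field are composed with the trace where necessary. Forms over the subfield are extended to $Y$ and suitably rescaled. Counting these forms gives the last column,
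$$\kappa=[C_Y:C_R]\,/\,|D|_\ell .$$

In every row, one of the listed forms is hyperbolic; call it $\gamma$. In the rows with $\kappa=1$, its stabilizer $D_\gamma$ is
$$Sp_j(q),\quad Sp_{j/2}(q)^2,\quad Sp_{j/2}(q^2),\quad\text{or}\quad Sp_j(q^{1/2}).$$
By [LS], a non-trivial irreducible module for any of these four groups has dimension at least $q^{j/4}/3$.

The group $Q_R$ acts on $V_\gamma$ through the abelian group $Q_R/C_R$. By (2.2), conjugation by $Q_Y$ permutes transitively the eigenspaces for all characters of this group. So $M:=V_\gamma^{Q_R}$ has dimension $\dim V_\gamma/[Q_R:C_R]$.

The proportion of hyperbolic forms among all forms on $Y$ is bounded below by a positive absolute constant. Summing over these forms gives
$$[C_Y:C_R]\,|Q_R|\,\dim M=O(\dim V).\tag{4.5}$$

Let $M_1\boxtimes M_2$ be an irreducible $(D_\gamma\times R')$-submodule of $M$. The sum of its $D$-translates is a submodule of $V^{Q_R}$ isomorphic to $(M_1{\uparrow}^D)\boxtimes M_2$.

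Let $U$ be any irreducible submodule of $M_1{\uparrow}^D$, and apply Lemma 2.1 to $U\boxtimes M_2$. Using (4.4), (4.5) and $\dim M\ge\dim M_1\dim M_2$, we obtain
$$\kappa\,|D|_\ell\,\dim M_1\le q^{O(1)}\dim U.\tag{4.6}$$

By [LMT], the irreducible degrees of $GL_a(q')$ are $O(a\,q'^{\,a(a-1)/2})$. Hence $\dim U=O(j^2|D|_\ell)$.

If $\kappa>1$, or if $M_1$ is non-trivial, then (4.6) gives $q^{j/4}\le j^2q^{O(1)}$. If $M_1$ is trivial, we may take $U$ trivial, and (4.6) gives $|D|_\ell\le q^{O(1)}$. Both inequalities fail for large $j$, uniformly in $q$. ∎

## 5. Restrictions in defining characteristic

From now on $S$ may also be linear. Let $\mathbf G$ be a simply connected simple algebraic group of classical type over $\mathbb F$, not of type $B$ if $p=2$. Let $h$ be its rank and $W$ its natural module, and put $d=\dim W$.

Let $\lambda=\sum a_i\omega_i\ne0$ be a restricted dominant weight. As in [MRT], put
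$$k=\sum_i\min(i,d-i)\,a_i .$$

### 5.1. Weights and tensors

If $a_i=0$ whenever $\min(i,d-i)>h/4$, we regard $\lambda$ as a partition $\alpha$. In type $A$ we regard it as a pair $(\alpha,\beta)$, recording its positive and negative coordinates. In both cases the total size is $k$.

In this situation every partition, or pair of partitions, dominated by $\lambda$ is a weight of $L(\lambda)$. This follows by applying the theorem of Suprunenko and Premet [Pr] to $\mathbf G$ or to a Levi subgroup of type $A$. That theorem says that a restricted irreducible module in type $A$ has the same weights as the corresponding Weyl module.

The next lemma is a variant of the bounds in [MRT].

**Lemma 5.1.** *If $1\le j\le\min(k,h/4)$, then $\dim L(\lambda)\ge\binom hj$.*

*Proof.* Suppose that $a_i\ne0$ for some $i$ with $\min(i,d-i)\ge j$. Then the Weyl group orbit of $\lambda$ is at least as long as that of $\omega_i$, which has length at least $\binom hj$.

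Otherwise $\alpha$ and $\beta$ have fewer than $j$ parts each. Remove $j$ nodes in total, and append each as a new part $1$ to the partition it came from. The resulting weight has between $j$ and $3j$ non-zero coordinates, so its orbit has length at least $\binom hj$. ∎

Call a pure tensor with factors in $W$ and $W^*$ *admissible* if its factors are pairwise orthogonal. In type $A$ this constrains only the pairs consisting of a vector and a covector.

**Lemma 5.2.** *Suppose that $k\le h/4$. There are $W_1,\dots,W_k\in\{W,W^*\}$ and a non-zero $\mathbf G$-homomorphism $\Phi$, from the span of the admissible tensors in $M=W_1\otimes\dots\otimes W_k$ to $L(\lambda)$, with the following property. For each admissible $y_1\otimes\dots\otimes y_k\in M^*$, some linear function on $L(\lambda)$ satisfies*
$$\Phi(x_1\otimes\dots\otimes x_k)\longmapsto\sum_{\sigma\in\Sigma}c_\sigma\prod_i\langle y_i,x_{\sigma(i)}\rangle .$$
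*Here $\Sigma$ is the group of permutations of like factors, and the $c_\sigma$ are scalars with $c_1=1$.*

*Proof.* Take $|\alpha|$ factors $W$ and $|\beta|$ factors $W^*$, where $\beta$ is empty outside type $A$. A product of antisymmetrized tensors is a maximal vector of weight $\lambda$ in $M$. So $L(\lambda)=M''/M'$ for some submodules $M'\subset M''$ of $M$.

Let $x^0$ be the tensor product of the first $|\alpha|$ standard basis vectors and the last $|\beta|$ dual basis vectors. Let $y^0\in M^*$ be the dual tensor. The weight of $x^0$ occurs in $L(\lambda)$, and its weight space in $M$ is $x^0\,\mathbb F\Sigma$. Hence there are $\xi,\eta\in\mathbb F\Sigma$ such that $x^0\xi\in M''$, the functional $y^0\eta$ kills $M'$, and $\langle y^0\eta,x^0\xi\rangle=1$.

The $\mathbf G$-translates of $x^0$ are the admissible tensors whose factors are linearly independent, and singular in the orthogonal case. These span all admissible tensors. Indeed, the perpendicular space of $k-1$ of the factors is spanned by singular vectors outside their span, so the factors can be replaced one at a time. The same applies to $y^0$.

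We can therefore define $\Phi(x)=x\xi+M'$ and use the functional $y\eta$. Evaluating at $x^0$ and $y^0$ gives $c_1=1$. ∎

### 5.2. A bound on the highest weight

For large $n$, the next result gives a bound of the kind anticipated in the introduction of [MRT].

**Proposition 5.3.** *Suppose that $S$ maps non-trivially to $\mathbf G$ and that $L(\lambda){\downarrow}_S$ is irreducible. Then $k=O(1)$, and $W{\downarrow}_S$ is irreducible.*

*Proof.* By [LS], $d\ge q^{n/2-O(1)}$. We also have $\dim L(\lambda)\le|S|^{1/2}$, and $\binom hj\ge4^j$ for $j\le h/4$. So Lemma 5.1 gives
$$k=O(n^2\log q),\qquad k\le h/4,\qquad \dim L(\lambda)\ge(d/3k)^k.$$

Put $t=\lceil\log_qk\rceil+4$, so that $t=O(\log n)$. Let $Y$ be totally singular of dimension $t$. If $S$ is linear, take instead any decomposition $N=Y\oplus N'\oplus Y^\sharp$ with $\dim Y=\dim Y^\sharp=t$, and put $C_Y=\mathrm{Hom}(Y^\sharp,Y)$ and $S_Y=SL(N')$.

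Each $W_i$ has a weight $\gamma$ on $Y$ with $\dot\gamma\ne0$, or with $\gamma\ne0$ in the linear case. The orbit of such a weight has length at least $q^{t-2}\ge2k$. We can therefore choose weights $\gamma_i$ of $W_i$ of this kind, with $\gamma_i\ne\pm\gamma_j$ for $i\ne j$.

Let $X_i\subseteq W_i$ be the corresponding weight spaces. All pure tensors in $X_1\otimes\dots\otimes X_k$ are admissible. Taking each $y_i$ in the dual weight space in Lemma 5.2, we see that $\Phi$ embeds this $S_Y$-module in $L(\lambda)$.

*Claim. The tensor product of any three of the $X_i$ has an $S_Y$-submodule of relative dimension $1/|N'|$.*

If $S$ is linear, one factor suffices. For a suitable $y\in Y$, all characters of the abelian group $\mathrm{Hom}(N',\langle y\rangle)$ occur in $X_i$ with the same multiplicity, since $\mathrm{Hom}(Y^\sharp,N')$ permutes the eigenspaces transitively. Take the fixed space of this group.

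Suppose that $S$ is not linear, and consider $X_1\otimes X_2\otimes X_3$. Choose $y_1,y_2,y_3\in Y$ with $\dot\gamma_i(\,\cdot\,,y_i)\ne0$ for at least one $i$. In the symplectic and unitary cases, require also that $\sum_i\gamma_i(y_i)=0$. This is possible because a ternary form has a non-trivial zero.

For $0\ne y\in Y$, let $E_y$ be generated by $C_{\langle y\rangle}$ and the $u(y,v)$ with $v\in N'$. Conjugation by $SL(Y)$ identifies these groups with one another, compatibly with $S_Y$. Let the common group act on $X_i$ through $E_{y_i}$, and trivially if $y_i=0$.

The diagonal action on $X_1\otimes X_2\otimes X_3$ factors through the additive group $N'$. By (2.2), the action of $Q_Y$ on one suitable factor permutes transitively the eigenspaces for all characters of $N'$. So the fixed space is as required, and the claim is proved.

We have $[S:S_Y]\le|N|^{4t}$ and $|N'|\ge|N|^{1/2}$. Applying the claim to $\lfloor k/3\rfloor$ disjoint triples and using irreducibility, we get
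$$(d/3k)^k\le|N|^{4t}\,d^k\,|N|^{-\lfloor k/3\rfloor/2}.$$
Since $3k\le|N|^{1/12}$, it follows that $k/12\le4t+1/2$. As $t\le\log_2k+5$, we conclude that $k=O(1)$.

Finally, suppose that $S$ stabilizes a proper non-zero subspace $W_0$ of $W$. In type $A$ this puts $S$ in a parabolic subgroup, which is reducible on $L(\lambda)$. In the other types we may assume $\dim W_0\ge d/2$, replacing $W_0$ by $W_0^\perp$ if necessary.

Then some translate of $x^0$ has all its factors in $W_0$. By irreducibility, $L(\lambda)$ is spanned by the images of the admissible tensors with factors in $W_0$.

Choose $y_1\ne0$ annihilating $W_0$, and $x_1$ with $\langle y_1,x_1\rangle=1$. Extend them to admissible tensors $y$ and $x$ with $\langle y_i,x_j\rangle=\delta_{ij}$. The functional attached to $y$ vanishes on the spanning set, but takes the value $1$ at $\Phi(x)$. This is a contradiction. ∎

## 6. Reduction theorems

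For Theorems A and B we may replace $H$ by $GS$, and then $G$ by a maximal subgroup containing it. By Aschbacher's theorem, $G$ then belongs to one of the classes $\mathcal C_1,\dots,\mathcal C_8$ described in [KL, Chapter 4], or to $\mathcal S$.

### Proof of Theorem A

In each case not listed in the theorem, we find two vectors as in Proposition 3.2.

*Class $\mathcal C_2$ with at least three blocks.* Take a totally singular plane inside one block if the blocks have dimension at least $6$, and inside a sum of six blocks otherwise. Its vectors have orbits of length at most $(nq)^{O(1)}|N|^{1/3}$.

*Class $\mathcal C_4$ with both factors of dimension at least $3$, and class $\mathcal C_7$.* Take a totally singular plane spanned by pure tensors. There are at most $q^{O(1)}|N|^{1/3}$ pure tensors.

*Class $\mathcal C_5$ with a subfield of index at least $3$.* Take a plane spanned by vectors defined over the subfield. Their orbits have length at most $q^{O(1)}|N|^{1/3}$.

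*Class $\mathcal C_6$.* Here $|G_0|\le q^{O(1)}n^{O(\log n)}$, so any totally singular plane will do.

*Class $\mathcal S$.* Let $T=G_0^{(\infty)}$. We have
$$q^{-O(1)}|N|\le(\dim V)^2\le|\mathrm{Aut}(T)|\le|T|^2,$$
so $2^n\le|N|\le|T|^3$. This rules out sporadic groups. By §2.1, it also rules out groups of Lie type in characteristic other than $\ell$.

If $T$ is alternating of degree $a$, then $n=O(a\log a)$. For large $a$, the only non-trivial irreducible module of $\mathsf A_a$ or its double cover of such dimension is the fully deleted permutation module [J, W]. Vectors of bounded support in that module have orbits of length $(nq)^{O(1)}$, and some of them span a totally singular plane.

If $T$ is of Lie type in characteristic $\ell$, apply Lemma 3.4. By the definition of $\mathcal S$, the module $N$ is not natural for $T$. So $|N|\ge q_T^{h^2/6}$ with $h$ large. The $6$-space in that lemma contains a totally singular plane, whose vectors have $G_0$-orbits of length at most $q^{O(1)}q_T^{O(h)}\le|N|^{2/5}$. ∎

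### Proof of Theorem B

Take $C$ large. Since $\dim V\le|\mathrm{Aut}(S)|^{1/2}$, the dimension $n$ is large. By Lemma 2.4, $r(V)$ is large too. We go through the structures in Theorem A.

Propositions 4.1 and 4.2 exclude all subspace stabilizers except those in cases (1) and (2) of Theorem B. Propositions 4.2 and 4.3 exclude decompositions into two subspaces, quadratic extension fields, and subfields of index two. A quadratic form gives case (3).

Two cases remain. By Lemma 3.1 with $i=6$, it suffices in each to find a totally singular $12$-space whose pointwise stabilizer in $G_0$ has index at most $nq^{O(1)}|N|^4$.

If $N=N_1\otimes N_2$ with $\dim N_1=2$, take $N_1\otimes E$, where $E\subseteq N_2$ is totally singular of dimension $6$. The index is at most $q^{O(1)}|N|^3$.

Suppose that $G$ preserves an extension field $K'$ of prime degree $b\ge3$. It is enough to find a totally singular $12$-space inside the $K'$-span of four vectors.

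- If $n/b\ge10$, use a totally singular $K'$-subspace of dimension $4$.
- If $4\le n/b<10$, then $b$ is large, and one singular $K'$-point suffices.
- If $n/b\le3$, then three vectors span $N$ over $K'$. ∎

### Proof of Theorem C

Take $C'$ large compared with $C$. Then $n$ is large, so $X$ is neither sporadic nor of exceptional Lie type.

*Case 1: $X$ is alternating of degree $a$, or a double cover.* By [LS], $a\ge q^{n/2-O(1)}$. By [W], faithful modules of the double cover then have dimension greater than $|S|$. So $X=\mathsf A_a$.

In the classification [KMT2, Theorems B and B′], a classical subgroup of large rank occurs only when it is $2$-transitive on $a$ or $a-1$ points, and $V$ is the heart of the permutation module. Then $\dim V\le q^n$, a contradiction.

*Case 2: $X$ is classical in characteristic different from $\ell$ and $p$.* Applying [LS] first to $S$ and then to $X$ gives $\dim V>|S|$, a contradiction.

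*Case 3: $X$ is classical in characteristic $\ell$.* Let $N_X$, $n_X$ and $q_X$ have the obvious meanings. The group $S$ lies in no proper parabolic subgroup of $X$. Indeed, the eigenspaces for the centre of the unipotent radical would form a system of imprimitivity on $V$.

Suppose that $X$ is linear. By [KT, Theorem 1.1], for large $n_X$ an irreducible proper subgroup outside the parabolic subgroups contains $Sp_{n_X}(q_X)$ as a normal subgroup, and $V$ is a Weil module. Then $\dim V\le q^n$, a contradiction. So $X$ is not linear.

Suppose next that $\dim V\le q_X^{Cn_X}$. Then $|N_X|\ge q^{C'n/C}$, and $|N_X|\le|S|^3$ by [LS]. The fixed space $N_X^S$ contains no non-zero singular vector, so it has dimension at most $2$.

Since $S$ is perfect, an irreducible submodule of $N_X/N_X^S$ is non-trivial. Apply Lemma 3.4(1) to it, and lift the resulting $6$-space to $N_X$. We obtain a totally singular plane whose vectors have $S$-orbits of length at most
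$$q^{O(n)}q_X^{O(1)}\le|N_X|^{2/5}.$$
This contradicts Proposition 3.2 for $X$.

Thus $\dim V>q_X^{Cn_X}$, and Theorem B applies to $S<X$. Since $S$ is perfect and lies in no parabolic subgroup, we get $S\le X_1<X$, where $(X_1,X)$ is a pair of one of the types in Theorem C(2). If $S\ne X_1$, repeat the argument with $X_1$ in place of $X$. Eventually we reach conclusion (2).

*Case 4: $X$ is classical in characteristic $p$.* We use Steinberg's theorems and the tensor indecomposability of $V$. After twisting by a field automorphism, $V$ is the restriction of a restricted module $L(\lambda)$ for a group $\mathbf G$ as in Section 5.

By Proposition 5.3, $W{\downarrow}_S$ is irreducible and $k=O(1)$. Since $\dim V\le d^k$, we have $d>q^{C''n}$, where $C''$ can be made as large as we please by increasing $C'$.

Let $QL$ be the stabilizer in $S$ of a singular point, with $Q$ its unipotent radical. The module $W$ affords a non-trivial linear character $\chi$ of $Q$. This is clear if $S$ is linear, and follows otherwise from Lemmas 2.4 and 3.1(1).

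The perfect group $L_\chi^{(\infty)}$ has index $q^{O(n)}$ in $S$, so it fixes no non-zero vector of $W$. Hence its socle on $W_\chi$ has an irreducible summand of dimension greater than $1$. In the terminology of [MRT], $W$ is *$Q$-linear large*.

For such $W$, [MRT, Theorem 1] states that a non-trivial restricted irreducible $\mathbf G$-module other than $W$ and $W^*$ is reducible over $S$. This gives conclusion (1). ∎

### Proof of Corollary D

Let $M$ be a maximal subgroup of $\Gamma$ containing $N_\Gamma(S)$. The conditions defining $\mathcal S$ exclude $M$ from $\mathcal C_1$, $\mathcal C_3$, $\mathcal C_5$ and $\mathcal C_8$. Primitivity and tensor indecomposability exclude $\mathcal C_2$ and $\mathcal C_4$.

Note that $\log\dim V=O(n^2\log q)$. This is much smaller than the degree of any non-trivial permutation representation or cross-characteristic representation of $S$.

If $M\in\mathcal C_7$, then $S$ therefore fixes each tensor factor, contrary to indecomposability. If $M\in\mathcal C_6$, then $\dim V=s^a$ for a prime $s$, and $S$ acts non-trivially on $\mathbb F_s^{2a}$. This forces $s=\ell$, which has been excluded.

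So $M\in\mathcal S$, and $X=M^{(\infty)}$ contains $S$. If $X\neq S$, then Theorem C applies. Its first conclusion is incompatible with $M\in\mathcal S$, and its second is excluded by hypothesis. Hence $X=S$ and $M=N_\Gamma(S)$. ∎
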